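# The derivative loss in Strichartz estimates on compact manifolds and bounded domains is sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed manifold of dimension $d\ge2$ we construct a smooth metric for which the loss of $1/p$ derivatives in the Strichartz estimates of Burq, Gérard and Tzvetkov is optimal for all admissible exponents. We construct smooth bounded Euclidean domains with the same lower bounds. On these spaces the known regularity thresholds for solving the nonlinear Schrödinger equation by iteration cannot be lowered. In particular, there is a smooth bounded domain in $\mathbb R^3$ on which the cubic flow is not $C^{1,\alpha}$ in $H^s$ for any $s<1$, and the quintic flow is not $C^{1,\alpha}$ in the energy space. We also prove that the defocusing cubic equation is globally well posed at the endpoint $H^1_0$ on every smooth bounded domain in $\mathbb R^3$.

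## 1. Introduction

Let $X$ be a closed Riemannian manifold of dimension $d\ge2$, or a smooth bounded domain in $\mathbb R^d$ with the Dirichlet Laplacian. The spaces $H^s$ are defined spectrally. Consider the estimate
$$\|e^{it\Delta}f\|_{L^p([0,1];L^q(X))}\lesssim\|f\|_{H^{s(p,q)}},\qquad s(p,q)=d\Big(\frac12-\frac1q\Big)-\frac1p. \tag{1}$$
It requires $1/p$ more derivatives than scaling predicts.

### Known results

Burq, Gérard and Tzvetkov [BGT1] proved (1) on all closed manifolds for admissible pairs, meaning $2/p+d/q=d/2$, $p\ge2$, $q<\infty$. For these pairs $s(p,q)=1/p$. Blair, Smith and Sogge [BSS2] proved (1) on domains for $p>2$, $q<\infty$, provided $1/p+1/q\le1/2$ if $d\ge3$, or $3/p+2/q\le1$ if $d=2$.

The endpoint $p=2$, $d\ge3$ is sharp on the sphere [BGT1]. Whether the other estimates can be improved on general manifolds is a question recorded in [BSS1], and to my knowledge it has remained open. There are power improvements on tori [BD] and on spheres and Zoll manifolds [BGT1, HS2]. For example, the $L^4_{t,x}$ loss on $S^2$ is $1/8$ rather than $1/4$. In nonpositive curvature there is a logarithmic improvement [HS1, HQ].

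Now let $\kappa\ge3$ be an odd integer and consider
$$i\partial_tu+\Delta u=\pm|u|^{\kappa-1}u. \tag{2}$$
On closed manifolds, (1) gives local well-posedness by iteration for
$$s>s_*:=\frac d2-\frac1{\kappa-1},$$
whereas the scaling exponent is $\frac d2-\frac2{\kappa-1}$. Special geometries do better. The cubic threshold on $S^2$ is $1/4$ [BGT2]. The energy-critical quintic equation can be solved by iteration in $H^1$ on $\mathbb T^3$ [HTT] and on Zoll 3-manifolds [H], although $s_*=5/4$. On general bounded domains in $\mathbb R^3$, Planchon [P] proved global well-posedness of the defocusing cubic equation for $1<s\le3$, which leaves out the energy space.

### New results

**Theorem 1.** *Let $d\ge2$. Every closed $d$-manifold carries a $C^\infty$ metric, and there is a bounded connected $C^\infty$ domain in $\mathbb R^d$, with the following property. There exist $N_j\to\infty$, $\varepsilon_j\to0$, unit vectors $\psi_j\in L^2$ spectrally supported in $N_j/2\le\sqrt{-\Delta}\le2N_j$, and sets $E_j\subset[0,\varepsilon_j]$ with $|E_j|\ge N_j^{-1-\varepsilon_j}$, such that*
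$$\|e^{it\Delta}\psi_j\|_{L^q}\ge N_j^{d(\frac12-\frac1q)-\varepsilon_j}\qquad(t\in E_j,\ 2\le q\le\infty).$$
*Consequently, for all $p,q\ge2$, estimate (1) fails if $s(p,q)$ is replaced by any smaller number.*

Thus all the Sobolev exponents in the estimates of [BGT1] and [BSS2] stated above are optimal.

**Theorem 2.** *Let $X$ be one of the closed manifolds of Theorem 1, or the three-dimensional domain. Let $s<s_*$, $0<T\le1$ and $\alpha>0$. There are smooth data $u_j(0)\to0$ in $H^s$ whose solutions of (2) exist on $[0,T]$ and satisfy*
$$\frac{\|u_j(T)-e^{iT\Delta}u_j(0)\|_{H^s}}{\|u_j(0)\|_{H^s}^{1+\alpha}}\longrightarrow\infty .$$
*In particular, the flow map on $H^s$ is not $C^{1,\alpha}$ at the origin.*

A contraction argument produces an analytic flow map. So the $H^1$ iteration theory for the quintic equation cannot be extended to all compact 3-manifolds or all bounded domains, even for small data. Theorem 2 does not assert blow-up or discontinuity of the flow.

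For the cubic equation in dimension three, $s_*=1$. We also treat this endpoint.

**Theorem 3.** *On every smooth bounded domain $\Omega\subset\mathbb R^3$, solutions of the cubic equation are unique in $L^\infty_tH^1_0$. The defocusing equation is globally well posed in $H^1_0(\Omega)$.*

### Idea of the construction

We build $N^{1-o(1)}$ quasimodes of frequency $\lambda\sim N$ that focus at one point, with the numbers $\lambda^2$ in an arithmetic progression of step $N^{1-o(1)}$. Their sum refocuses $N^{1-o(1)}$ times.

Each quasimode is a beam running around a circuit. It travels a distance comparable to $\log N$ near a hyperbolic periodic orbit, which Fourier transforms its transverse profile. It then crosses a focus and a very weak "phase plate". The plate is designed so that four circuits produce a phase equal to a product of two fractional parts. A telescoping identity combines such phases into one quadratic in $\lambda$. The quantization condition then constrains $\lambda^2$ instead of $\lambda$.

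The construction borrows the Zak transform [Z], comb states like those of [GKP], and the confocal unstable resonator of laser optics [S]. Prescribing a return map near a homoclinic tangency is in the spirit of [GTS].

## 2. Conventions and elementary waves

Put $n=d-1$, $e(t)=e^{2\pi it}$ and $i^c=e^{i\pi c/2}$. On $\mathbb R^n$ define
$$\mathcal F_kf(y)=k^{n/2}\int e(-k\,y\cdot w)f(w)\,dw,\qquad \hat f=\mathcal F_1f .$$

Fix an integer $a$, large in terms of $d$, and put $m=a^2$. The integer $B$ tends to infinity, and all frequencies satisfy $\lambda\asymp B^{m+1}\log B$.

Implied constants may depend on $a$, on the ball $V$ below and on orders of differentiation, but not on $B$ or $\lambda$. **Exponents $C$ in $B^C$ depend only on $d$.** Thus $B^C$ is a small power of $\lambda$ when $a$ is large.

We use the following terms.

- A function $h$ is *tame* if $\|h\|_{C^l}\lesssim B^{C(l+1)}$ for every $l$.
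- It is *negligible* if all its Schwartz seminorms (on a bounded set, all its $C^l$ norms) are $O(B^{-K})$ for every $K$.
- A function $u$ is an *approximate solution* on a set if $\|u\|_2+\|(\Delta+\lambda^2)u\|_2\lesssim B^C$ there.
- We write $u\approx u'$ on a set if $\lambda\|u-u'\|_2+\|\nabla(u-u')\|_2\lesssim B^C$ there.

**Gluing.** Let $\chi$ be a fixed cutoff. If $u,u'$ are approximate solutions and $u\approx u'$ on $\operatorname{supp}\nabla\chi$, then $\chi u+(1-\chi)u'$ is an approximate solution.

**Beams.** For a fixed metric $dr^2+\mathsf g_r(y)$ and tame $h$, put $A=(\det\mathsf g_r)^{-1/4}h(y)$. Then $(\Delta+\lambda^2)(e^{i\lambda r}A)=e^{i\lambda r}\Delta A$. So
$$e^{i\lambda r}(\det\mathsf g_r)^{-1/4}h(y) \tag{3}$$
is an approximate solution, which we call the beam with profile $h$. Plane and spherical waves are examples.

**Focusing.** Write $z=z_0+r\omega$ in $\mathbb R^d$. For tame $F$ on $S^n$, the function
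$$HF(z)=\Big(\frac\lambda{2\pi}\Big)^{n/2}\int_{S^n}e^{i\lambda(z-z_0)\cdot\omega'}F(\omega')\,d\omega'$$
solves the Helmholtz equation. Stationary phase, applied to $HF$ and to $\nabla HF=i\lambda H(\omega'F)$, gives on $1/4\le r\le1/2$
$$HF\approx r^{-n/2}\big(i^{-n/2}e^{i\lambda r}F(\omega)+i^{n/2}e^{-i\lambda r}F(-\omega)\big). \tag{4}$$
By gluing we obtain an approximate solution $\widetilde HF$ on $r\le2$. It equals $HF$ for $r\le1/4$ and the right side of (4) for $r\ge1/2$.

## 3. The phase plate

**Proposition 4.** *Fix a ball $V\subset\mathbb R^n$ and $\zeta\in\mathbb C$ with $|\zeta|=1$. Let $\gamma\asymp B^{3-m}$ and $L\asymp\log B$. For large $B$ there exist a real $\phi\in C_c^\infty(V)$, a point $y_0\in V$, a number $N\asymp B^{m+1}\log B$ and a finite set $\Lambda\subset(0,\infty)$ such that:*

1. *$\|\phi\|_{C^l}\lesssim B^{3(l+1)-a}$ for every $l$.*
2. *$\#\Lambda\gtrsim B^{m+1-2a}$. For $\lambda,\lambda'\in\Lambda$ we have $\lambda/N=1+O(B^{-a})$ and $\lambda^2-\lambda'^2\in4\pi^2B^m\mathbb Z$.*
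3. *For each $\lambda\in\Lambda$, with $k=\gamma\lambda/2\pi$, there are tame $f,g\in C_c^\infty(V)$ with $|f(y_0)|\ge1$ such that*
$$\mathcal F_kf-g\ \text{ is negligible},\qquad f=\zeta e^{i\lambda(L+\phi)}g. \tag{5}$$
*On $\operatorname{supp}g$ we have $\lambda|\nabla\phi|\lesssim B^C$ and $\nabla^2\phi=0$.*

*Proof.* Let $[x]$ denote a nearest integer to $x$.

**Step 1: four Fourier transforms.** For $A\in C_c^\infty((-\frac12,\frac12)^2)$, define a Schwartz function on $\mathbb R$ by
$$G_A(l+u)=\int A(u,v)e(lv)\,dv\qquad(l\in\mathbb Z,\ |u|\le\tfrac12).$$
Summing the Fourier series in $v$ gives, for $l\in\mathbb Z$ and $|v|\le\frac12$,
$$\widehat{G_A}(l+v)=\int A(u,v)e(-uv)e(-lu)\,du.$$
Define $T_\theta G(x)=e(\theta[x])\hat G(x)$. This operator depends only on $\theta$ modulo 1. The last formula shows that $T_\theta G_A=G_{A'}$, where
$$A'(v,\theta-u)=e(-uv)A(u,v),$$
as long as $A'$ is supported in the open square.

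Fix $A$ supported in $[-0.1,0.1]^2$ such that $G=G_A$ satisfies $G(0)=1$. Let $|\theta|,|\theta'|\le1/4$. Under $T_\theta,T_{\theta'},T_\theta,T_{\theta'}$ in turn, a point of the support moves as follows:
$$(u,v)\to(v,\theta-u)\to(\theta-u,\theta'-v)\to(\theta'-v,u)\to(u,v).$$
It stays in $[-0.35,0.35]^2$. Moreover
$$uv+v(\theta-u)+(\theta-u)(\theta'-v)+(\theta'-v)u=\theta\theta'.$$
Therefore
$$T_{\theta'}T_\theta T_{\theta'}T_\theta G=e(-\theta\theta')G. \tag{6}$$
All intermediate functions and their Fourier transforms are supported in $\mathbb Z+[-0.35,0.35]$. They lie in a fixed bounded subset of the Schwartz space.

**Step 2: a telescoping identity.** For $\nu>0$ put
$$b_i=[\nu B^{-i}],\qquad\theta_i=\nu B^{-i}-b_i,\qquad P_l=\sum_{i=a}^{l-a}\theta_i\theta_{l-i}.$$
Expanding the products gives
$$P_l\equiv(l-2a+1)\nu^2B^{-l}-2\nu B^{-l}\sum_{i=a}^{l-a}b_iB^i\pmod1 .$$
Since $B$ is an integer, it follows that
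$$BP_{m+1}-P_m\equiv\nu^2B^{-m}-2\nu B^{1-a}b_{m+1-a}\pmod 1. \tag{7}$$

Form a list $\alpha_1,\dots,\alpha_J$ by concatenating blocks $(\alpha,\alpha',\alpha,\alpha')$ as follows:

- for each $a\le i\le m+1-a$, take $B$ blocks with $(\alpha,\alpha')=(-B^{-i},B^{i-m-1})$;
- for each $a\le i\le m-a$, take one block with $(\alpha,\alpha')=(B^{-i},B^{i-m})$.

Then $J\asymp B$ and $|\alpha_j|\le B^{-a}$. If $|\theta_i|\le1/4$ for $a\le i\le m+1-a$, then (6) gives
$$T_{\nu\alpha_J}\cdots T_{\nu\alpha_1}G=e(BP_{m+1}-P_m)G. \tag{8}$$

**Step 3: the frequencies.** Put
$$b=[JLB^{a-1}/2],\qquad \nu_0=bB^{m+1-a},\qquad N=2\pi\nu_0.$$
Define $\delta$ by $J(L+\delta)=2bB^{1-a}$. Then $\delta=O(B^{-a})$ and $N\asymp B^{m+1}\log B$. Consider the numbers
$$\nu=\nu_0+\sum_{i=a}^{m-a}c_iB^i+t,\qquad c_i\in\mathbb Z\cap[0,B/10],\quad 0\le t\le1 .$$
They satisfy $b_{m+1-a}=b$, and $0\le\theta_i\le1/4$ for $a\le i\le m+1-a$.

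As $t$ runs over $[0,1]$, the quantity $\nu^2B^{-m}$ increases by more than 1. For each choice of digits we may therefore select one $t$ with
$$\zeta^Je(\nu^2B^{-m})=1. \tag{9}$$
Let $\Lambda$ consist of the resulting numbers $\lambda=2\pi\nu$. Assertion 2 follows.

For such $\nu$, define $G_0=G$ and
$$G_j=\zeta\, e(\nu(L+\delta))\,T_{\nu\alpha_j}G_{j-1}. \tag{10}$$
By (7), (8) and (9), $G_J=G_0$. From now on $j$ is taken modulo $J$.

**Step 4: a single plate.** Choose points $y_j$ so that the balls of radius $3\rho$ about them have disjoint closures in $V$, with $\rho\asymp1/B$. Put $k_0=\gamma\nu_0$, and note that $k=\gamma\nu\asymp B^4\log B$. Write $y=(y^1,y')$ and set
$$h_j(y)=k^{n/4}G_j(\sqrt k\,y^1)\,e^{-\pi k|y'|^2}.$$
Then $\mathcal F_kh_j$ is given by the same formula with $\hat G_j$ in place of $G_j$. Hence $\mathcal F_k$ maps
$$\sum_je\big(k\,y_{j+1}\cdot(y-y_j)\big)h_j(y-y_j)\quad\text{to}\quad\sum_je(-k\,y\cdot y_{j-1})(\mathcal F_kh_{j-1})(y-y_j).$$

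Let $\chi$ be a cutoff equal to 1 on $|y|\le1$ and supported in $|y|\le3/2$. Define $f$ and $g$ by multiplying the $j$-th terms of these two sums by $\chi((y-y_j)/\rho)$. The changes are negligible because $\rho\sqrt k\gtrsim B$. So $\mathcal F_kf-g$ is negligible. Both functions are tame, and $|f(y_0)|=k^{n/4}$.

Let $\Sigma$ be a smooth real function with $\Sigma(x+1)=\Sigma(x)+1$ and $\Sigma=0$ on $[-0.4,0.4]$. Define
$$\phi(y)=\sum_j\chi\Big(\frac{y-y_j}{2\rho}\Big)\Big(\delta+\gamma\,y\cdot y_{j-1}+\gamma\,y_{j+1}\cdot(y-y_j)+\alpha_j\Sigma\big(\sqrt{k_0}\,(y-y_j)^1\big)\Big).$$
This function does not depend on $\lambda$, and it satisfies assertion 1.

On the support of the $j$-th term of $g$, the number $x=\sqrt k(y-y_j)^1$ lies within $0.35$ of an integer. Also $\sqrt{k_0}(y-y_j)^1=x+O(B^{3-a})$. So the factor $\Sigma(\cdot)$ equals $[x]$ near this support. The identity in (5) now follows term by term from (10). Near this support $\phi$ is locally affine with gradient $O(\gamma)$, which gives the last assertion. ∎

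## 4. Passing a hyperbolic orbit

Let $e^S\asymp B^{m-3}$. Apply Proposition 4 with $\gamma=2e^{-S}$ and $V\subset\{|y|<1.1\}$. For $\tau\in\mathbb R^n$ define
$$v(s,\tau)=e^{-i\lambda|\tau|^2/2}e^{ns/2}\Big(\exp\big(\tfrac{ie^{2s}}{4\lambda}\Delta\big)f\Big)(e^s\tau). \tag{11}$$
Let $\mathcal A=\sum_{i<j}(\tau_i\partial_j-\tau_j\partial_i)^2$ be the angular Laplacian. It is zero if $n=1$.

**Lemma 5.**

(a) *$2i\lambda\partial_sv+\Delta_\tau v+\lambda^2|\tau|^2v=0$.*

(b) *The $L^2_\tau$ norms of $v,\partial_sv,\partial_s^2v$ and $\mathcal Av$ are $O(B^C)$, uniformly in $s$.*

(c) *Put $s'=S-s$. For $|\tau|\le2$,*
$$v\approx e^{-i\lambda|\tau|^2/2}e^{ns/2}f(e^s\tau)\quad\text{on }|s|\le3,$$
$$v\approx i^{-n/2}e^{i\lambda|\tau|^2/2}e^{ns'/2}g(e^{s'}\tau)\quad\text{on }|s'|\le3 .$$

(d) *$v$ is negligible on the set where $s,s'\ge\log1.9$ and $0.6\le|\tau|\le2$.*

*Proof.* Part (a) follows by differentiating (11). The formula for the free Schrödinger kernel gives
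$$v=\Big(\frac\lambda{\pi i}\Big)^{n/2}e^{-ns/2}e^{i\lambda|\tau|^2/2}\int e^{i\lambda e^{-s}(-2\tau\cdot y+e^{-s}|y|^2)}f(y)\,dy. \tag{12}$$

The map $f\mapsto v(s,\cdot)$ is unitary and commutes with rotations. By (12), translating $s$ by $c$ corresponds to replacing $f$ by $e^{nc/2}f(e^cy)$. So $\partial_s$ corresponds to $y\cdot\nabla+n/2$. Since $f$ is tame, (b) follows.

Because $k=\lambda e^{-S}/\pi$, formula (12) can also be written as
$$v=i^{-n/2}e^{i\lambda|\tau|^2/2}e^{ns'/2}\Big(\exp\big(-\tfrac{ie^{2s'}}{4\lambda}\Delta\big)\mathcal F_kf\Big)(e^{s'}\tau). \tag{13}$$
Replacing $\mathcal F_kf$ by $g$ makes a negligible change in the ranges considered. Part (c) follows from (11), (13) and the bound $\|(e^{it\Delta}-1)h\|_{H^l}\lesssim|t|\|h\|_{H^{l+2}}$.

For (d), suppose first that $s\le S/2$. On the support of $f$ we have $e^{-s}|y|\le1.1/1.9<0.58$. So the phase in (12) is uniformly nonstationary, with large parameter $\lambda e^{-s}\gtrsim B^{m/2}$. Each integration by parts gains a factor $B^{C-m/2}$, which proves the claim. For $s\ge S/2$, use (13) and $g$ in the same way. ∎

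## 5. The geometry

Let $\mathbf e$ be a unit vector in $\mathbb R^n$.

**Proposition 6.** *In each setting of Theorem 1 there are a small ball $V_0$ about $\mathbf e$ and a family of spaces $X_\Phi$, indexed by real $\Phi\in C_c^\infty(V_0)$ of small supremum norm. All of them contain the same Euclidean ball $D=\{|z-z_0|<1/4\}$, and they have the following property.*

*Given a ball $V\subset V_0$, one can choose $\gamma,L,\zeta$ in Proposition 4 so that, whenever $\Phi=\phi$ on $V$, each $\lambda\in\Lambda$ admits a smooth approximate solution $u_\lambda$ on $X_\Phi$ that vanishes on the boundary and satisfies*
$$u_\lambda=HF_\lambda\ \text{ on }D,\qquad F_\lambda\text{ tame},\qquad|F_\lambda(\omega_0)|\gtrsim1 .$$
*Here $\omega_0$ is independent of $\lambda$. All bounds are independent of the values of $\Phi$ outside $V$.*

In both constructions, $\chi(\tau)$ is a cutoff equal to 1 for $|\tau|\le0.6$ and supported in $|\tau|<0.7$.

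### 5.1. Euclidean domains

Write $z=(x,y)\in\mathbb R\times\mathbb R^n$ and use the parabolic coordinates
$$x=(\sigma^2-|\tau|^2)/2,\qquad y=\sigma\tau\qquad(\sigma>0).$$
Put $z_0=(-2,2\mathbf e)$ and $r=|z-z_0|$. We use four mirrors:

- $\Gamma_1=\{\sigma=1,\ |\tau|\le3/4\}$, facing $\sigma>1$;
- $\Gamma_2=\{\sigma=2,\ |\tau|\le3/4\}$, facing $\sigma<2$;
- $\Gamma_3$, a small cap of the paraboloid $r=x+3$ about $(-2,\mathbf e)$, facing $r<x+3$;
- $\Gamma_4$, a small cap of the sphere $r=1$ about $(-2,3\mathbf e)$, facing $r<1$.

The waves will occupy the cavity $\{1\le\sigma\le2,\ |\tau|\le0.7\}$, the ball $r\le1/2$, and thin neighbourhoods of two segments. The first segment joins $(15/8,\mathbf e)\in\Gamma_2$ to $(-2,\mathbf e)$. It misses $\Gamma_1$, on which $|y|\le3/4$. The second joins $(-2,\mathbf e)$ to $(-2,3\mathbf e)$.

Let $X_0$ be a large ball with four thin disjoint smooth obstacles removed, one behind each mirror and having that mirror in its boundary.

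For $y\in V_0$, let $Z(y)$ be the point of $\Gamma_3$ with second coordinate $y$. Let $\omega(y)$ be the unit vector from $Z(y)$ towards $z_0$. This is a stereographic chart of $S^n$. Obtain $X_\Phi$ by moving $\Gamma_4$ to $r=1+\Phi(y)/2$ in the direction $\omega(y)$.

**The wave in the cavity.** Take $S=\ell\log4$, with $\ell$ an integer and $e^S\asymp B^{m-3}$. In parabolic coordinates,
$$(\sigma^2+|\tau|^2)(\Delta+\lambda^2)=\partial_\sigma^2+\frac{n-1}\sigma\partial_\sigma+\lambda^2\sigma^2+\Delta_\tau+\lambda^2|\tau|^2+\sigma^{-2}\mathcal A .$$
For $1\le\sigma\le2$ put
$$w_j^\pm=\pm e^{i\lambda(3j\pm(\sigma^2-1)/2)}\,\sigma^{-n/2}\,v(j\log4\pm\log\sigma,\tau).$$
Apply the operator above to $w_j^\pm$. By Lemma 5(a), what remains is a unimodular factor times
$$\Big(\partial_\sigma^2+\frac{n-1}\sigma\partial_\sigma+\sigma^{-2}\mathcal A\Big)(\sigma^{-n/2}v).$$
So $w_j^\pm$ is an approximate solution, by Lemma 5(b). We also have the exact cancellations
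$$w_j^-+w_j^+=0\ \text{ on }\sigma=1,\qquad w_j^++w_{j+1}^-=0\ \text{ on }\sigma=2 .$$

Consider
$$\chi(\tau)\Big(w_0^++\sum_{j=1}^{\ell-1}(w_j^-+w_j^+)+w_\ell^-\Big).$$
There are $O(\log B)$ terms. By Lemma 5(d), the cutoff errors are negligible for the middle terms, and for the two end terms where $\sigma\ge1.9$. In the latter region Lemma 5(c) gives
$$\chi w_0^+\approx e^{i\lambda(x-1/2)}f(y),\qquad\chi w_\ell^-\approx-i^{-n/2}e^{i\lambda(3\ell+1/2-x)}g(y). \tag{14}$$
Glue the end terms to these plane waves in $1.9\le\sigma\le1.95$, and continue the plane waves to $\Gamma_3$. The result is an approximate solution that vanishes on the first two obstacles.

**The return path.** For tame $h\in C_c^\infty(V)$, define $h^\sharp$ on $S^n$ by $h^\sharp(\omega(y))=|Z(y)-z_0|^{n/2}h(y)$. Put
$$W[h]=e^{-i\lambda x}h(y)-i^{-n/2}e^{3i\lambda}\widetilde Hh^\sharp,$$
where each beam ends at the mirror it meets. By (4) and the equation $r=x+3$, the function $W[h]$ vanishes on $\Gamma_3$. Continue the plane waves (14) by
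$$e^{-i\lambda/2}\,\overline{W[\bar f]}-i^{-n/2}e^{i\lambda(3\ell+1/2)}W[g].$$
Near $\Gamma_4$ this equals
$$r^{-n/2}\Big(-i^ne^{-i\lambda(7/2+r)}f^\sharp+i^{-3n/2}e^{i\lambda(3\ell+7/2+r)}g^\sharp\Big).$$
Choose $L=3\ell+9$ and $\zeta=i^{-5n/2}$. By (5), the last expression vanishes at $r=1+\phi/2$. This defines $u_\lambda$.

On $D$ we have $u_\lambda=HF_\lambda$, with $F_\lambda(\omega)=c_1g^\sharp(\omega)+c_2f^\sharp(-\omega)$ and $|c_1|=|c_2|=1$. The two terms have disjoint supports, so we may take $\omega_0=\omega(y_0)$. Near $\Gamma_4$, the function $u_\lambda$ vanishes outside the directions $\omega(V)$. So the other values of $\Phi$ play no role.

### 5.2. Closed manifolds

We use three pieces: two Euclidean unit balls, and the cavity
$$(\mathbb R/2\mathbb Z)_\sigma\times\{|\tau|\le1\},\qquad\text{with metric }c\,(d\sigma^2+|d\tau|^2),\quad c=1+|\tau|^2.$$
Extend each piece slightly past its boundary. Each has an entrance and an exit, with coordinates $(r,y)$, $y$ near $\mathbf e$, in which the metric is $dr^2+\mathsf g_r(y)$.

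- For a ball with centre $z_0$, use $z=z_0+r\omega(y)$, where $\omega$ is a chart of $S^n$. The entrance is at $r=-1$ and the exit is at $r=1$.
- The cavity entrance is $(0,\mathbf e)$, with $r=\sigma-|\tau|^2/2$ and $y=e^\sigma\tau$.
- The cavity exit is $(1,\mathbf e)$, with $r=\sigma'+|\tau|^2/2$ and $y=e^{-\sigma'}\tau$, where $\sigma'=\sigma-1$.

In the last two cases one checks directly that $|\nabla r|=1$ and $\nabla r\perp\nabla y$. The Jacobians are $ce^{n\sigma}$ and $ce^{-n\sigma'}$. So $(\det\mathsf g_r)^{-1/4}$ equals, respectively,
$$c^{-(d-2)/4}e^{n\sigma/2}\quad\text{and}\quad c^{-(d-2)/4}e^{-n\sigma'/2}. \tag{15}$$

Join the three pieces cyclically, exit to entrance, by tubes of the form (interval)$\times V_0$. At each end, identify the $y$ coordinates, and identify the $r$ coordinates up to a constant. Give each tube a metric $dr^2+\mathsf g_r(y)$ by interpolating $\mathsf g_r$, with $\mathsf g_r=|dy|^2$ on a stretch of the last tube.

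The two cavity charts have the same orientation, while those of each ball differ by $(-1)^n$. Since there are two balls, the union is orientable. A small neighbourhood of the pieces and the tube axes is therefore $S^1\times D^n$ with an orientable 1-handle attached to one boundary component. This is a pair of pants if $d=2$, and a genus two handlebody if $d\ge3$. It embeds in $\mathbb R^d$, hence in the given manifold. Shrink $V_0$ and extend the metric to the whole manifold.

On the flat stretch, choose a smooth $\beta(r)$ rising from 0 to 1 and constant near both ends. Define $X_\Phi$ by replacing the metric there with
$$\mathsf n^2dr^2+|dy|^2,\qquad\mathsf n=1+\beta'(r)\Phi(y).$$
There $\Delta=(\mathsf n^{-1}\partial_r)^2+\mathsf n^{-1}\nabla_y\cdot\mathsf n\nabla_y$. By the last assertion of Proposition 4, $e^{i\lambda(r+\beta(r)\phi(y))}g(y)$ is an approximate solution. Thus this stretch multiplies the profile $g$ by $e^{i\lambda\phi}$.

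Take $S$ an odd integer with $e^S\asymp B^{m-3}$. In the cavity,
$$(\Delta+\lambda^2)\big(c^{-(d-2)/4}w\big)=c^{-(d+2)/4}\big(\partial_\sigma^2+\Delta_\tau+\lambda^2c+q_0\big)w$$
for a fixed smooth function $q_0$. By Lemma 5,
$$c^{-(d-2)/4}e^{i\lambda\sigma}\chi(\tau)v(\sigma,\tau)$$
is an approximate solution on the universal cover, for $1\le\sigma\le S-1$.

By Lemma 5(c) and (15), we can glue it in $1\le\sigma\le2$ to the entrance beam (3) with profile $f$. In $S-2\le\sigma\le S-1$ we glue it to the exit beam with profile $i^{-n/2}e^{i\lambda S}g$, now with $\sigma'=\sigma-S$. Project to the cavity by summing the $O(\log B)$ translates.

Continue the exit beam through the tubes using (3), and through the balls using $\widetilde H$. By (4), each ball multiplies the profile by $i^{-n}$. The beam returns to the cavity entrance with profile
$$i^{-5n/2}e^{i\lambda(S+L_0+\phi)}g,$$
where $L_0$ is a fixed constant. With $L=S+L_0$ and $\zeta=i^{-5n/2}$, this profile is exactly $f$, by (5). So the wave closes up.

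Take $D$ in the first ball. There $F_\lambda(\omega(y))$ is $g(y)$ times a fixed positive function and a unimodular constant, so $\omega_0=\omega(y_0)$ works again. The wave meets the plate only over $V$. Proposition 6 is proved. ∎

## 6. Proof of Theorem 1

**A common test function.** Since $F_\lambda$ is tame, there is $\eta=B^{-C}$ such that, for large $B$,
$$|F_\lambda(\omega)-F_\lambda(\omega_0)|\le\tfrac12|F_\lambda(\omega_0)|\qquad\text{if }|\omega-\omega_0|\le2\eta.$$
Let $\chi_0\ge0$ be a cutoff supported in the unit ball of $\mathbb R^d$ and equal to 1 near 0. Define $h$ by
$$\int e^{i(z-z_0)\cdot\xi}\,\overline{h(z)}\,dz=N^{-d/2}\chi_0\Big(\frac{\xi/N-\omega_0}\eta\Big).$$
The function $h$ is negligible outside $D$. Restrict it to $D$ and regard it as a function on $X_\Phi$. By scaling,
$$\|h\|_{q'}\lesssim N^{-d(1/2-1/q)}\qquad(2\le q\le\infty). \tag{16}$$
Since $|\lambda/N-1|\lesssim B^{-a}=o(\eta)$, the definition of $H$ gives $|\langle u_\lambda,h\rangle|\gtrsim\eta^nN^{-1/2}$.

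Put $R=B^{3a}$ and $K=\#\Lambda$. Multiply each $u_\lambda$ by a suitable unimodular constant. For large $B$ we then have
$$\|u_\lambda\|_2^2+\|(\Delta+\lambda^2)u_\lambda\|_2^2\le R^2,\qquad\langle u_\lambda,h\rangle\ge R^{-1}N^{-1/2},\qquad K\ge N/R. \tag{17}$$

**Evolving the sum.** Expand in eigenfunctions and apply Cauchy–Schwarz in $\lambda$. For any bounded functions $M_\lambda$ this gives
$$\Big\|\sum_\lambda M_\lambda(-\Delta)u_\lambda\Big\|_2^2\le KR^2\,\sup_{\mu}\sum_\lambda\frac{|M_\lambda(\mu)|^2}{1+(\mu-\lambda^2)^2}. \tag{18}$$
Let $\Pi$ be the indicator function of $[N^2/4,4N^2]$, and put $U=\Pi(-\Delta)\sum_\lambda u_\lambda$. The numbers $\lambda^2$ are 1-separated, so (18) gives $\|U\|_2\lesssim R\sqrt K$.

For $0\le t\le R^{-6}$ take $M_\lambda(\mu)=e^{-it\mu}\Pi(\mu)-e^{-it\lambda^2}$. Then
$$|M_\lambda(\mu)|\le2\min(1,R^{-6}|\mu-\lambda^2|),$$
so the supremum in (18) is $O(R^{-6})$. Hence
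$$\Big\|e^{it\Delta}U-\sum_\lambda e^{-it\lambda^2}u_\lambda\Big\|_2\lesssim R^{-2}\sqrt K. \tag{19}$$

Define
$$E=[0,R^{-6}]\cap\Big(\frac1{2\pi B^m}\mathbb Z+[0,N^{-2}]\Big).$$
Then $|E|\gtrsim R^{-6}B^mN^{-2}$, so $|E|\ge R^{-7}N^{-1}$ for large $B$. For $t\in E$, assertion 2 of Proposition 4 shows that the phases $e^{-it\lambda^2}$ agree with one another up to $O(B^{-a})$. By (17),
$$\Big|\sum_\lambda e^{-it\lambda^2}\langle u_\lambda,h\rangle\Big|\ge\tfrac12KR^{-1}N^{-1/2}\ge\tfrac12R^{-3/2}\sqrt K .$$
This dominates the error in (19). So $\psi=U/\|U\|_2$ satisfies $|\langle e^{it\Delta}\psi,h\rangle|\gtrsim R^{-5/2}$. By (16), for large $B$,
$$\|e^{it\Delta}\psi\|_q\ge R^{-3}N^{d(1/2-1/q)}\qquad(t\in E). \tag{20}$$
Note that $R^7\le N^{21/a}$.

**A single space.** Choose disjoint balls $V_j$ in a compact subset of $V_0$, and large integers $a_j>3(j+1)$. Apply the construction with $V=V_j$ and $a=a_j$. Take $B_j$ so large that the estimates above hold and $\|\phi_j\|_{C^j}\le c_02^{-j}$, where $c_0$ is small. The required size of $B_j$ does not depend on the other plates.

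The sum $\Phi=\sum_j\phi_j$ belongs to $C_c^\infty(V_0)$ and equals $\phi_j$ on $V_j$. So (20) holds on the one smooth space $X_\Phi$ for every $j$. This proves Theorem 1 with $\varepsilon_j=21/a_j$. ∎

## 7. Proof of Theorem 2

The known cases of (1), Sobolev embedding, and Hölder's inequality in time when $\kappa=3$ give
$$\|e^{it\Delta}f\|_{L^{\kappa-1}([0,1];L^\infty)}\lesssim_\varepsilon\|f\|_{H^{s_*+\varepsilon}}\qquad(\varepsilon>0). \tag{21}$$
Write $N=N_j$. Put $\|f\|_*=\|f\|_2+N^{-l}\|f\|_{H^l}$, with $l=d$ on a closed manifold and $l=2$ on the domain. The standard product and interpolation inequalities give
$$\||f|^{\kappa-1}f\|_*\lesssim\|f\|_\infty^{\kappa-1}\|f\|_*,\qquad\|f\|_{H^{s_*+\varepsilon}}\lesssim N^{s_*+\varepsilon}\|f\|_* .$$

Fix $\delta>0$ with $(\kappa-1)\delta<\alpha(s_*-s)$. Set
$$A=N^{-s_*-\delta},\qquad\vartheta=N^{-(\kappa-1)\delta},\qquad u(0)=A\psi_j,\qquad u_L=e^{it\Delta}u(0).$$
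The local $H^l$ solution satisfies, by Duhamel's formula and (21),
$$\sup_t\|u\|_*+N^{-s_*-\varepsilon}\|u\|_{L^{\kappa-1}L^\infty}\lesssim_\varepsilon A+\|u\|_{L^{\kappa-1}L^\infty}^{\kappa-1}\sup_t\|u\|_* .$$
For each $\varepsilon<\delta$ and large $j$, a continuity argument extends $u$ to $[0,1]$ and bounds the left side by $O_\varepsilon(A)$. Therefore
$$\|u\|^{\kappa-1}_{L^{\kappa-1}L^\infty}+\|u_L\|^{\kappa-1}_{L^{\kappa-1}L^\infty}\le\vartheta N^{o(1)},\qquad\|u-u_L\|_{L^\infty L^2}\le A\vartheta N^{o(1)}.$$
It follows that
$$\langle u(T)-u_L(T),u_L(T)\rangle=\mp i\int_0^T\langle|u|^{\kappa-1}u,u_L\rangle\,dt=\mp i\int_0^T\|u_L\|_{\kappa+1}^{\kappa+1}\,dt+O(A^2\vartheta^2N^{o(1)}).$$
By Theorem 1, the last integral is at least
$$A^{\kappa+1}N^{d(\kappa-1)/2-1-o(1)}=A^2\vartheta N^{-o(1)},$$
which dominates the error. Since $\|u_L(T)\|_{H^{-s}}\asymp AN^{-s}$, we obtain
$$\|u(T)-u_L(T)\|_{H^s}\ge\vartheta N^{-o(1)}\|u(0)\|_{H^s}.$$
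Finally $\|u(0)\|_{H^s}\asymp N^{s-s_*-\delta}$, and the choice of $\delta$ gives the stated limit.

If the flow map has a derivative at 0, that derivative is $e^{iT\Delta}$, as one sees by testing on eigenfunctions. So the flow map is not $C^{1,\alpha}$ there. ∎

## 8. Proof of Theorem 3

This section is independent of the construction. It combines Planchon's bilinear estimate with Yudovich's uniqueness argument, which was used on closed manifolds in [BGT1].

For dyadic $N\ge1$ write $f_N=1_{[N,2N)}(\sqrt{1-\Delta})f$. Planchon [P, Proposition 2.2] proved that free solutions satisfy, for $K\le N$ and $|I|=1/N$,
$$\|f_Kg_N\|_{L^2(I\times\Omega)}+N^{-1}\|f_K\nabla g_N\|_{L^2(I\times\Omega)}\lesssim KN^{-1/2}\|f_K\|_I\|g_N\|_I, \tag{22}$$
where $\|\cdot\|_I$ is the conserved $L^2$ norm. Taking equal frequencies and using $\|\nabla f\|_4^2\lesssim\|f\|_4\|\Delta f\|_4$ gives
$$\|f_K\|_{L^4(I\times\Omega)}+K^{-1}\|\nabla f_K\|_{L^4(I\times\Omega)}\lesssim K^{1/4}\|f_K\|_I. \tag{23}$$
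By Duhamel's formula, averaged over the initial time, both estimates hold for general functions if we set
$$\|f\|_I=|I|^{-1/2}\|f\|_{L^2(I\times\Omega)}+|I|^{1/2}\|(i\partial_t+\Delta)f\|_{L^2(I\times\Omega)}.$$

Let $u,\tilde u\in L^\infty([0,T];H^1_0)$ be solutions with the same data. Extend both to negative times by the free flow. Put $w=u-\tilde u$ and $G=(i\partial_t+\Delta)w$. Constants below depend on the $H^1$ bounds. By Sobolev embedding,
$$(i\partial_t+\Delta)u\in L^\infty L^2,\qquad\|G(t)\|_{H^{-1}}\lesssim\|G(t)\|_{6/5}\lesssim\|w(t)\|_2 .$$

Fix $0<t\le\min(T,1)$, and let $\|\cdot\|$ denote the norm of $L^2([t-1,t]\times\Omega)$. We claim that for dyadic $R\ge2$,
$$\|uw\|^2\lesssim(\log R)\|w\|^2+R^{-1}. \tag{24}$$

Put $d_N=\|w_N\|+N^{-1}\|G_N\|$, so that $\sum d_N^2\lesssim\|w\|^2$. For any partition of $[t-1,t]$ into intervals of length at most $1/N$,
$$\sum_{K\le N}K^2\|u_K\|_I^2\lesssim1\ \text{ for each }I,\qquad\sum_I|I|\,\|w_N\|_I^2\lesssim d_N^2. \tag{25}$$

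We split $uw$ into three parts. First,
$$\|uw_{>R}\|\le\|u\|_{L^\infty L^6}\|w_{>R}\|_{L^\infty L^3}\lesssim R^{-1/2}.$$

Second, let $N\le R$ and $K>N$. Using (22) and (25) on intervals of length $1/K$ gives $\|u_Kw_N\|\lesssim(N/K)d_N$. These terms sum to $O((\log R)^{1/2}\|w\|)$.

It remains to sum $h_N=u_{\le N}w_N$ over $N\le R$. Write $h_N=\operatorname{div}A_N-b_N$, where
$$A_N=u_{\le N}\nabla\Delta^{-1}w_N,\qquad b_N=\nabla u_{\le N}\cdot\nabla\Delta^{-1}w_N .$$
On an interval of length $1/N$, (23) and (25) give
$$\sum_{K\le N}K\|u_K\|_I\lesssim(\log R)^{1/2},\qquad \|\nabla u_{\le N}\|_{L^4(I\times\Omega)}\lesssim N^{1/4}.$$
Apply (22) to the products in which $u$ is undifferentiated, and (23) to the others. Summing over the intervals yields
$$\|h_N\|+N^{-1}\|\nabla h_N\|+N\|A_N\|\lesssim(\log R)^{1/2}d_N,\qquad\|b_N\|\lesssim d_N .$$
Let $Y=\max_{R'\le R}\|\sum_{N\le R'}h_N\|$. Expand the square and integrate by parts in $\langle\sum_{N'<N}h_{N'},h_N\rangle$. There is no boundary term, since $h_{N'}\in H^1_0$. We get
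$$Y^2\lesssim\log R\sum_{N'\le N\le R}\frac{N'}Nd_{N'}d_N+Y\sum_{N\le R}d_N .$$
Hence $Y^2\lesssim(\log R)\|w\|^2$, which proves (24). The same bound holds for $\tilde uw$.

The $L^2$ energy identity for $w$ now gives
$$\|w(t)\|_2^2\le C_1\log R\int_0^t\|w(t')\|_2^2\,dt'+C_1R^{-1}.$$
By Gronwall's inequality, $\|w(t)\|_2^2\le C_1R^{C_1t-1}$. Letting $R\to\infty$ shows that $w=0$ on an interval whose length depends only on the $H^1$ bounds. Iterating proves uniqueness.

For energy-subcritical powers on any domain, weak $H^1_0$ solutions exist. Their uniqueness implies strong continuity in time, conservation of mass and energy, and continuous dependence on the data [C, §3.3]. In the defocusing case the conservation laws make the solutions global. ∎
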